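\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\ov}{\overline}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Unconditional uniformity of stably integral points]{Unconditional uniformity of stably integral points on abelian varieties minus torsion translates of a theta divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

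\begin{abstract}
We prove, without assuming any conjecture, a uniform bound for the number of stably $S$-integral points on an abelian variety of dimension at least two from which sufficiently many torsion translates of an irreducible ample divisor have been removed. The bound is $C^{\#S}$, where $C$ depends only on the dimension and the degrees involved. It does not depend on the Mordell--Weil rank, on the places of bad reduction, or on the number field. It applies, for instance, to the Jacobian of any curve of genus $g\geq2$ minus the $n$-torsion translates of its theta divisor, once $n$ is large in terms of $g$.
\end{abstract}

\maketitle

\addtocounter{section}{-1}
\section{Introduction}

\subsection{Uniformity of integral points.}
Let $A$ be an abelian variety over a number field $K$, let $D\subset A$ be an ample effective divisor, and let $S$ be a finite set of places of $K$ containing the archimedean ones. Faltings \cite{F} proved that any model of $A\setminus D$ has finitely many $S$-integral points. Their number can be inflated by changing the model. To obtain a meaningful uniformity problem one counts the set $(A\setminus D)(K,S)^{stable}$ of points which are integral on the \emph{stable} model of $(A,D)$; see Section \ref{stable}.

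Following the work of Caporaso, Harris and Mazur \cite{CHM} on rational points, Abramovich \cite{A} and Pacelli \cite{P} deduced from the Lang--Vojta conjecture that this set is uniformly bounded for elliptic curves. Abramovich and Matsuki \cite{AM} did the same for principally polarized abelian surfaces, and predicted the following:

\begin{quote}
\emph{The cardinality of $(A\setminus D)(K,S)^{stable}$ is bounded in terms of $K$, $S$, the dimension of $A$ and the degree of $D$.}
\end{quote}

Results for other pairs of logarithmic general type, again conditional, are in \cite{ADT}. In all these papers the Lang--Vojta conjecture is applied to high fibered powers of a family.

\subsection{What is known without conjectures.}
The unconditional bounds in the literature involve invariants of $A$. For elliptic curves, the bounds of Silverman \cite{Si} and Hindry--Silverman \cite{HS} are exponential in the Mordell--Weil rank, and also depend on the number of bad places or on the Szpiro ratio. The uniform Mordell--Lang theorems of \cite{DGH,K,GGK}, and their extension to semiabelian varieties \cite{HLY}, remove the dependence on heights but remain exponential in a rank.

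When $D$ has many components, one can avoid the Mordell--Weil group by using unit equations or the Subspace Theorem, as Corvaja and Zannier \cite{CZ} do for curves. But a stably integral point gives units only away from the places of bad reduction, and the number of these places is unbounded in a family. The resulting estimates therefore depend on that number or on the height of $(A,D)$.

\subsection{Torsion translates.}
We prove the prediction above for a class of boundaries which exists on every abelian variety of dimension $g\geq2$.

Let $\Theta$ be an irreducible ample divisor on $A_{\ov K}$. Put
$$M=\cO_A\bigl(2\Theta+2[-1]^*\Theta\bigr),\qquad \fh=\max\{1,h_F(A)\},$$
where $h_F$ is the stable Faltings height, and let $\hat h$ be the N\'eron--Tate height of $M$.

\begin{definition}\label{admissible}
Let $e\geq1$. A finite set $\Sigma\subset A(\ov K)$ is \emph{$e$-admissible} if
\begin{enumerate}
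\item $\Sigma=-\Sigma$;
\item $\hat h(t)\leq\fh/e$ for all $t\in\Sigma$ (for instance, $\Sigma$ consists of torsion points);
\item $\Sigma$ lies on no effective divisor $Z$ with $Z\cdot\Theta^{g-1}\leq e$.
\end{enumerate}
\end{definition}

\begin{maintheorem}
Fix $g\geq2$ and $d\geq1$. There is a number $e=e(g,d)$, and for every $\delta$ a number $C=C(g,d,\delta)$, with the following property. Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and $D$ an ample effective divisor on $A$ with $D^g\leq\delta$. Suppose that $D_{\ov K}$ contains $\Theta+\Sigma$, where $\Theta$ is an irreducible ample divisor with $\Theta^g\leq d$ and $\Sigma$ is $e$-admissible. Then for every $S$,
$$\#(A\setminus D)(K,S)^{stable}\leq C^{\#S}.$$
\end{maintheorem}

The hypothesis on $\Sigma$ is automatic in two natural situations.

\begin{corollary}\label{cor:level}
For every $g\geq2$ there is an $n_0$ with the following property. Let $(A,\Theta)$ be a principally polarized abelian variety of dimension $g$ over a number field $K$. Assume that over $\ov K$ no factor in its decomposition as a polarized variety is an elliptic curve; this holds for the Jacobian of every smooth curve of genus $g$. Then for $n\geq n_0$,
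$$\#\bigl(A\setminus(\Theta+A[n])\bigr)(K,S)^{stable}\leq C(g,n)^{\#S}.$$
\end{corollary}

\begin{corollary}\label{cor:simple}
For $g\geq2$ and $d\geq1$ there is a $q_0$ with the following property. Let $A/K$ be geometrically simple of dimension $g$, and let $\Theta$ be a geometrically irreducible divisor with $\Theta^g\leq d$. If $\Sigma=-\Sigma$ is any Galois stable set of $q\geq q_0$ torsion points, then
$$\#\bigl(A\setminus(\Theta+\Sigma)\bigr)(K,S)^{stable}\leq C(g,d,q)^{\#S}.$$
\end{corollary}

The torsion points need not be rational over $K$. In these cases the conclusion is stronger than the prediction of \cite{AM}, since only the cardinality of $S$ enters. We know of no earlier unconditional bound, on a family dominating the moduli space of abelian varieties, which is free of both the rank and the bad reduction.

We do \emph{not} prove the prediction for a single theta divisor, nor for elliptic curves, and we have not computed the constants.

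\subsection{The method.}
Two integral points determine a rational function $f$ on $A$. Outside $S$, the values $f(t)$ for $t\in\Sigma$ are confined to an adelic box whose size does not grow with $\Sigma$. On the other hand, we show in Theorem \ref{values} that the height of the vector $(f(t))_{t\in\Sigma}$ exceeds any given multiple of the size of this box, once $e$ is large. The excess must come from $S$. This produces approximations so good that the Subspace Theorem applies with no loss from the height of $A$, and the bad places never have to be added to $S$.

That a divisor of positive canonical height tends to meet torsion points is the idea behind Ih's conjecture; see \cite{BIR}, and \cite{JLS} for abelian varieties over function fields. The uniform positivity we need is the gap principle of Gao, Ge and K\"uhne \cite{GGK}. We also rely on Zhang's theory of heights \cite{Z}, Evertse's quantitative Subspace Theorem \cite{E}, and a formula of de Jong and Shokrieh \cite{JS}.

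Section \ref{sec:projective} contains two estimates in projective space. Section \ref{sec:metrics} translates stable integrality into the language of canonical metrics. The Main Theorem is proved in Section \ref{sec:proof}.

\subsection{Conventions.}
For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends the usual one on $\QQ$, and $n_v=[K_v:\QQ_v]/[K:\QQ]$. For a vector or a linear form $x$, we write $|x|_v$ for the maximum norm and $h(x)=\sum_vn_v\log|x|_v$. We put $s=\#S$, so that $[K:\QQ]\leq2s$.

The height $h(X)$ of an $n$-dimensional effective cycle in $\PP^N$ is the height of its Chow form. Up to an error bounded in terms of $N$ and $\deg X$, it equals the arithmetic intersection number $\ov{\cO(1)}^{\,n+1}\cdot X$ for the maximum norm \cite{BGS}. We use the standard properties of adelic line bundles \cite{Z}. In particular, intersection numbers of nef ones on effective cycles are nonnegative. Also, if two semipositive metrics on an ample $L$ have logarithms differing by at most $c_v$ at each $v$, then the normalized heights $\ov L^{\,n+1}/((n+1)L^n)$ differ by at most $\sum n_vc_v$.

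\section{Two uniform estimates in projective space}\label{sec:projective}

\subsection{Very good approximations.}
For a linear form $\ell$ and a vector $x$ with $\ell(x)\neq0$, put
$$\lambda_v(\ell,x)=\log\frac{|\ell|_v\,|x|_v}{|\ell(x)|_v}.$$
We need the following case of the main theorem of \cite{E}. In its statement, norms and heights are Euclidean at the archimedean places.

\begin{theorem}[Evertse]\label{evertse}
For each $v\in S$ let $\ell_{1v},\dots,\ell_{kv}$ be independent linear forms on $K^k$ of height at most $B$. The nonzero $x\in K^k$ with $h(x)\geq B$ and
$$\sum_{v\in S}n_v\log\frac{\prod_i|\ell_{iv}(x)|_v}{|\det(\ell_{1v},\dots,\ell_{kv})|_v\,|x|_v^k}<-\Bigl(k+\frac12\Bigr)h(x)$$
lie in at most $c(k)^s$ proper linear subspaces.
\end{theorem}

If the approximation is good enough, the restriction $h(x)\geq B$ can be dropped.

\begin{lemma}\label{approx}
For $k\geq2$ there are numbers $\Lambda(k)$ and $c(k)$ with the following property. Let $B\geq1$, and for each $v\in S$ let $\ell_v$ be a nonzero linear form on $K^k$ of height at most $B$. Then the $x\in K^k$ at which no $\ell_v$ vanishes and which satisfy
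$$\mu(x):=\sum_{v\in S}n_v\lambda_v(\ell_v,x)\geq\Lambda(k)\,(h(x)+B)$$
lie in at most $c(k)^s$ proper linear subspaces.
\end{lemma}

{\bf Proof.} Passing to Euclidean norms changes $\mu$ and the heights by amounts bounded in terms of $k$. So it suffices to prove the lemma for these norms, with $\Lambda=5k$. Now all $\lambda_v\geq0$.

Suppose first that $h(x)\geq B$. Complete $\ell_v$ to a basis by adding all coordinate functions but one, omitting one on which $\ell_v$ has a largest coefficient at $v$. The left side of the inequality in Theorem \ref{evertse} is then at most $-\mu(x)+\log k$, so that theorem applies.

To a solution with $h(x)<B$ attach the integers
$$\gamma_v=\lfloor 2s\,n_v\lambda_v(\ell_v,x)/\mu(x)\rfloor,\qquad v\in S.$$
They are nonnegative and $s\leq\sum\gamma_v\leq2s$, so there are at most $8^s$ possibilities for $(\gamma_v)$. Let $x_1,\dots,x_k$ be such solutions with the same $(\gamma_v)$. At every place $|\det(x_i)|_v\leq\prod|x_i|_v$. For $v\in S$, choose orthonormal coordinates, the first of which is proportional to $\ell_v$, and expand along the first row. This gives
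$$|\det(x_i)|_v\leq k_v\prod_i|x_i|_v\cdot\max_i\exp(-\lambda_v(\ell_v,x_i)),$$
where $k_v=k$ for archimedean $v$ and $k_v=1$ otherwise. Moreover $n_v\lambda_v(\ell_v,x_i)\geq\gamma_v\Lambda B/2s$. If the determinant were nonzero, the product formula would give $0\leq kB+\log k-5kB/2$, which is false. Hence the solutions with given $(\gamma_v)$ lie in one proper subspace.\qed

\subsection{Points of small height.}
The next statement is a uniform form of Zhang's inequality between the height of a variety and the heights of its points. Statements of this type are known; compare \cite{DP} and the use of determinants in \cite{Y}. We include a proof because we need the factor $\frac12$ to be independent of the dimension.

\begin{proposition}\label{zhang}
Given $N$ and $\Delta$, there are numbers $m$ and $c$ with the following property. If $X\subset\PP^N_{\ov\QQ}$ is an irreducible variety of dimension $n$ and degree at most $\Delta$, then the points $x\in X(\ov\QQ)$ with
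$$h(x)<\frac12\cdot\frac{h(X)}{(n+1)\deg X}-c$$
lie on a hypersurface of degree $m$ which does not contain $X$.
\end{proposition}

{\bf Proof.} Finitely many Hilbert polynomials occur, so we may fix one. Let $\pi:\cX\to H$ be the universal family over the Hilbert scheme, which is projective. For large $m$ the sheaf $\pi_*\cO(m)$ is locally free of rank
$$r=\deg X\cdot m^n/n!+O(m^{n-1}),$$
commutes with base change, and is generated by the forms of degree $m$. By Knudsen and Mumford \cite{KM},
$$\det\pi_*\cO(m)=\bigotimes_{i=0}^{n+1}E_i^{\otimes\binom mi},$$
where the line bundles $E_i$ do not depend on $m$, and $E_{n+1}$ is the pullback of $\cO(1)$ under the Chow form. The Chow form is injective on the locus of integral subschemes. On this locus, therefore, every height on $H$ is $O(h(X)+1)$. So the height of $[X]$ with respect to $\det\pi_*\cO(m)$ is
$$\Bigl(\frac{m^{n+1}}{(n+1)!}+O(m^n)\Bigr)h(X)+O_m(1).$$

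Suppose that a subset of $X(\ov\QQ)$ lies on no hypersurface of degree $m$ not containing $X$. Then it contains points $x_1,\dots,x_r$ at which the evaluation determinant of $H^0(X,\cO(m))$ is nonzero. This determinant is a global section of $(\det\pi_*\cO(m))^{-1}\otimes\cO(m,\dots,m)$ on the fibered power $\cX^r_H$. The height of a line bundle is bounded below away from the zeros of a section, so
$$mr\max_ih(x_i)\geq\Bigl(\frac{m^{n+1}}{(n+1)!}+O(m^n)\Bigr)h(X)-O_m(1).$$
Divide by $mr$, and fix first a large $m$ and then a large $c$.\qed

\section{Stable pairs and canonical metrics}\label{sec:metrics}

In this section $A$, $\Theta$, $M$ and $\fh$ are as in the introduction, with $g\geq2$, with $\Theta^g\leq d$, and with $\Theta$ defined over $K$. From now on, the constants implicit in $O(\cdot)$ depend only on $g$ and $d$.

The line bundle $M$ is symmetric and numerically equivalent to $4\Theta$, hence very ample and normally generated. We rigidify it at the origin and give it the canonical metrics $\|\cdot\|_v$, obtaining a nef adelic line bundle $\ov M$. For a section $\sigma$, let $\|\sigma\|_{v,\sup}$ be its supremum norm on $A(\ov K_v)$.

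\subsection{Stably integral points and the N\'eron model.}\label{stable}
Let $v$ be a finite place. After a finite extension of $K_v$, the identity component $G$ of the N\'eron model of $A$ is semiabelian, and $(A,D)$ has a stable model $(\cP,\cD)$ in the sense of Alexeev \cite{Al}. As in \cite{AM}, a point $P\in(A\setminus D)(K)$ is \emph{stably $S$-integral} if, for every $v\notin S$, the section of $\cP$ extending $P$ is disjoint from $\cD$. We shall bound a set which is at least as large.

\begin{definition}
Let $Z$ be an effective divisor on $A$. A point $P$ is \emph{N\'eron integral at $v$ with respect to $Z$} if the closure of the translate $Z-P$ in the semiabelian model $G$ is disjoint from the zero section.
\end{definition}

This condition is unchanged by extending the ground field. It passes to smaller divisors and to sums of divisors.

\begin{lemma}\label{neron}
A stably $S$-integral point is N\'eron integral with respect to $D$ at all $v\notin S$.
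\end{lemma}

{\bf Proof.} The action of $A$ on itself extends to an action of $G$ on $\cP$; this is part of the structure of a stable model. Consider the orbit map $G\to\cP$ of the section $P$. The inverse image of $\cD$ is closed, contains $D-P$, and misses the zero section.\qed

\subsection{Projective coordinates.}
For a divisor $Y$ on $A$, put
$$\eta(Y)=\frac{\ov M^{\,g}\cdot Y}{M^g}.$$
This canonical height is additive in $Y$ and invariant under $[-1]$.

\begin{lemma}\label{coordinates}
After an extension of $K$ of degree $O(1)$, there are a basis $s_0,\dots,s_N$ of $H^0(A,M)$ and numbers $c_v\geq0$ with $\sum n_vc_v=O(\fh)$, such that the following hold.
\begin{enumerate}
\item $\bigl|\log\max_i\|s_i(x)\|_v\bigr|\leq c_v$ for all $v$ and all $x\in A(\ov K_v)$.
\item For a nonzero section $\sigma=\sum a_is_i$, write $h(\sigma)=h(a_0,\dots,a_N)$. Then $\eta(\dv\sigma)=h(\sigma)+O(\fh)$.
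\end{enumerate}
\end{lemma}

{\bf Proof.} The pairs $(A,M)$ in question are parametrized by a Deligne--Mumford stack of finite type over $\QQ$, which is quasi-finite over the moduli of polarized abelian varieties. Cover it by the images of finitely many quasi-finite maps from affine varieties $T$. By stratifying, we may assume that over each $T$ the sections of $M$ form a free module with basis $s_0,\dots,s_N$, and that the Chow form of the embedded fiber has regular coefficients which do not vanish simultaneously.

Our pair is the fiber at a point $b$ of some $T$, over an extension of $K$ of bounded degree. Quasi-finiteness, together with the comparison of the Faltings height with a height on the moduli space \cite[V.4]{FC}, gives $\sum n_v\log^+|b|_v=O(\fh)$.

We use the Nullstellensatz in the following form. Suppose that forms $F_i$ of degree $u$, with coefficients in $\cO(T)$, have no common zero on a closed subscheme of $\PP^N_T$. Then on the fiber of that subscheme at $b$,
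\begin{equation}\label{nss}
\bigl|\log\max_i|F_i(x)|_v-u\log|x|_v\bigr|\leq\beta_v:=\beta\log^+|b|_v+\beta^0_v.
\end{equation}
Here $\beta$ and $\beta_v^0$ do not depend on $b$, and $\beta_v^0$ depends only on the place of $\QQ$ under $v$ and vanishes for almost all of them. Thus $\sum n_v\beta_v=O(\fh)$.

The sections $[2]^*s_i$ are quartic forms in the $s_j$ with no common zero. So the bounded function $\varphi(x)=\log\max\|s_i(x)\|_v$ satisfies $|\varphi(2x)-4\varphi(x)|\leq\beta_v$. It follows that $|\varphi|\leq\beta_v/3$, which proves (1).

Let $\Phi(u_0,\dots,u_g)$ be the Chow form of $A$. Then $\Phi(a,u_1,\dots,u_g)$ is the Chow form of $\dv\sigma$. Its coefficients are forms of degree $M^g$ in $a$, with no common zero $a\neq0$. By (\ref{nss}), $h(\dv\sigma)=M^g\,h(\sigma)+O(\fh)$. By (1), $h(\dv\sigma)=\ov M^{\,g}\cdot\dv\sigma+O(\fh)$. This proves (2).\qed

\subsection{The height of an ample divisor.}
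The following lemma is the essential use of the hypothesis $g\geq2$.

\begin{lemma}\label{gap}
There is $c_0=c_0(g,d)>0$ such that $\eta(Y)\geq c_0\fh$ for every irreducible divisor $Y\subset A_{\ov K}$ numerically equivalent to $\Theta$.
\end{lemma}

{\bf Proof.} The gap principle \cite[Theorem 1.2]{GGK} reads as follows. Let $X$ be an irreducible subvariety which generates $A$, and let $X^\circ$ be the complement of the union of the positive-dimensional cosets in $X$. Then the points of $X^\circ$ with $\hat h\leq c\,\fh$ are not Zariski dense in $X$, where $c>0$ depends only on $g$ and $\deg_\Theta X$.

The divisor $Y$ is ample, so its stabilizer is finite. Since $g\geq2$, it is not a coset, and hence it generates $A$. By the theorems of Ueno and Kawamata, $Y^\circ$ is open and nonempty. So the essential minimum of $\hat h$ on $Y$ is at least $c\,\fh$. By Zhang's theorem on successive minima \cite[Theorem 1.10]{Z}, this essential minimum is at most $(\ov M^{\,g}\cdot Y)/(M^{g-1}\cdot Y)=4\eta(Y)$.\qed

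\subsection{The size of a section at an integral point.}

\begin{lemma}\label{size}
Assume that $A$ is semistable over $K$. There are numbers $\kappa_v\geq0$, zero at the archimedean places and satisfying $\sum n_v\kappa_v=O(\fh)$, with the following property. If $v$ is finite, $\sigma\in H^0(A,M)$ is nonzero, and $t\in A(K)$ is N\'eron integral at $v$ with respect to $\dv\sigma$, then
$$\log\|\sigma(t)\|_v\geq\log\|\sigma\|_{v,\sup}-\kappa_v.$$
\end{lemma}

{\bf Proof.} Let $U\subset A(\ov K_v)$ be the group of integral points of $G$. Up to a constant factor, the metric on the translate of $M$ by $t$ is given on $U$ by a line bundle on $G$, namely the cubical extension \cite{MB}. The special fiber of $G$ is integral. So, after scaling, the translate of $\sigma$ extends to a section whose divisor is the closure of $\dv\sigma-t$. By hypothesis this section is a generator along the zero section. Hence
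$$\|\sigma(t)\|_v=\sup_{x\in t+U}\|\sigma(x)\|_v.$$

We now use non-archimedean uniformization and theta functions; see \cite{BL,FRSS,JS}. The group $A(\ov K_v)/U$ is a dense subgroup of a real torus $\RR^r/\Gamma$, on which $M$ defines a flat metric $|\cdot|$. Let $u(x)$ be the logarithm of the supremum of $\|\sigma\|_v$ on the coset $x$. The Fourier expansion of $\sigma$ expresses $u(x)+\frac12|x|^2$ as a locally finite maximum of affine functions on $\RR^r$, so this function is convex.

Let the periodic function $u$ attain its maximum at $x_0$. The convex function $u(x)+\frac12|x-x_0|^2$ is at most $u(x_0)+\frac12|x-x_0|^2$, with equality at $x_0$. Its only subgradient at $x_0$ is therefore zero, and it is everywhere at least $u(x_0)$. Consequently
$$\max u-\min u\leq\kappa_v:=\rho_v^2/2,$$
where $\rho_v$ is the diameter of $\RR^r/\Gamma$.

It remains to bound $\sum n_v\rho_v^2$. Over $\ov K$, the bundle $M$ is the pullback of a principal polarization under an isogeny $A\to A_0$ of degree $h^0(M)=O(1)$. Then $h_F(A_0)\leq h_F(A)+O(1)$. Also $\rho_v=O(\rho_{0,v})$, where $\rho_{0,v}$ is the diameter of the torus of $A_0$, since one lattice has bounded index in the other.

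Let $I_v$ be the mean square distance to the origin on the torus of $A_0$. For any points $x,y$ of this torus, the distance of $x$ to the origin is at most the sum of those of $y$ and $x-y$. Averaging over $y$ gives $\rho_{0,v}^2\leq4I_v$. The formula of de Jong and Shokrieh \cite[Theorem A]{JS} writes $h_F(A_0)$ as the sum of $\sum_{v\nmid\infty}n_vI_v$, a constant depending on $g$, nonnegative archimedean terms, and a positive multiple of the N\'eron--Tate height of the theta divisor. Hence $\sum_{v\nmid\infty}n_vI_v=O(\fh)$.\qed

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Values of a rational function at small points.}
We keep the notation of Section \ref{sec:metrics}. The point of the next theorem is that $R$ is arbitrary.

\begin{theorem}\label{values}
For every integer $R\geq2$ there are numbers $e_R$ and $C_R$, depending only on $g$, $d$ and $R$, with the following property. Let $\Sigma$ be $e_R$-admissible, and let $\sigma,\sigma'$ be sections of $M$ which vanish at no point of $\Sigma$. Suppose that $f=\sigma'/\sigma$ has a pole along an irreducible divisor $Y$ numerically equivalent to $\Theta$. Then
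$$h\bigl((f(t))_{t\in\Sigma}\bigr)\geq\frac R{16}\,\eta(Y)-C_R.$$
\end{theorem}

{\bf Proof.} Put $n=gR$. Let $X\subset A^R\times\PP^{R-1}$ be the closure of the graph of
$$(x_1,\dots,x_R)\longmapsto(f(x_1):\dots:f(x_R)).$$
On $X$ we have the nef adelic line bundles $\ov M_R=\sum_ip_i^*\ov M$ and $\ov F$, the pullback of $\cO_{\PP^{R-1}}(1)$ with the maximum norm.

\subsubsection{} \emph{We have $\ov F\cdot\ov M_R^{\,n}\geq(R-1)\,M_R^n\,\eta(Y)$.}

The first coordinate $z_1$ is a section of $\ov F$ of norm at most $1$ everywhere. Therefore $\ov F\cdot\ov M_R^{\,n}\geq\ov M_R^{\,n}\cdot\dv z_1$. For $i\geq2$ the function $z_1/z_i=f(x_1)/f(x_i)$ vanishes along $p_i^{-1}(Y)$. So the effective divisor $\dv z_1$ contains the strict transforms of these $R-1$ divisors. Each of them is birational to $Y\times A^{R-1}$, and contributes at least
$$\frac{n!}{(g!)^R}\,(\ov M^{\,g}\cdot Y)\,(M^g)^{R-1}=M_R^n\,\eta(Y).$$

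\subsubsection{} \emph{Let $j$ and $k\geq2nj$ be positive integers, and put $\ov L=k\ov M_R+j\ov F$. Then}
\begin{equation}\label{normalized}
\frac{\ov L^{\,n+1}}{(n+1)L^n}\geq\frac{j(R-1)}2\,\eta(Y).
\end{equation}

The map to $\PP^{R-1}$ is given by the sections $\sigma'(x_i)\prod_{l\neq i}\sigma(x_l)$ of $M_R$. So $M_R-F$ is effective, and
$$L^n\leq(k+j)^nM_R^n\leq2k^nM_R^n.$$
All terms in the binomial expansion of $\ov L^{\,n+1}$ are nonnegative, so $\ov L^{\,n+1}\geq(n+1)jk^n\,\ov F\cdot\ov M_R^{\,n}$. Now apply the previous step.

\subsubsection{} \emph{A projective embedding.}

Take the basis $(s_i)$ of Lemma \ref{coordinates}, and $C_1=C_1(g,d)$ with $\sum n_vc_v\leq C_1\fh$. Fix an integer $j\geq16(3C_1+1)/c_0$, and then an integer $a$ such that $k=1+a^2\geq2nj$.

Embed each factor $A$ in $\PP^N\times\PP^N$ by $x\mapsto\bigl((s_i(x))_i,(s_i(ax))_i\bigr)$, apply the $j$-th Veronese map to $\PP^{R-1}$, and take the Segre product. This embeds $X$ by sections of $L$. The degree of $X$ and the dimension of the ambient space are bounded in terms of $g$, $d$ and $R$.

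The isomorphism $[a]^*M\cong M^{\otimes a^2}$ is an isometry. So by Lemma \ref{coordinates}(1), the logarithms of the maximum norm and of the metric of $\ov L$ differ by at most $2Rc_v$ at $v$. Note that this error does not grow with $j$ or $k$. From (\ref{normalized}) we obtain
$$\frac{h(X)}{(n+1)\deg X}\geq\frac{j(R-1)}2\,\eta(Y)-2RC_1\fh-C',$$
where $C'$ depends only on $g$, $d$ and $R$. For the same reason, the point $x\in X$ lying over $(t_1,\dots,t_R)\in\Sigma^R$ satisfies
$$h(x)\leq k\sum_i\hat h(t_i)+2RC_1\fh+j\,h\bigl((f(t))_{t\in\Sigma}\bigr).$$

\subsubsection{} \emph{Conclusion.}

Apply Proposition \ref{zhang} to $X$. The equation of the exceptional hypersurface, of degree $m=m(g,d,R)$, pulls back to a nonzero section of $m(k+j)M_R$ on $A^R$. Put $e_R=4m(k+j)d$.

By admissibility, evaluation on $\Sigma$ is injective on $H^0(A,M^{\otimes m(k+j)})$. Taking tensor powers, evaluation on $\Sigma^R$ is injective on the sections of $m(k+j)M_R$. Hence some point $x$ as above is off the exceptional hypersurface. Since $k\hat h(t_i)\leq\fh$, the two preceding inequalities give
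$$j\,h\bigl((f(t))_{t\in\Sigma}\bigr)\geq\frac{j(R-1)}4\,\eta(Y)-(3C_1+1)R\,\fh-C''$$
with $C''=C''(g,d,R)$. The first term on the right is at least $jR\,\eta(Y)/8$. By Lemma \ref{gap} and the choice of $j$, we have $(3C_1+1)R\,\fh\leq jR\,\eta(Y)/16$. Divide by $j$.\qed

\subsection{From points to sections.}\label{sections}
Let $(A,D)$, $\Theta$ and $\Sigma$ be as in the Main Theorem, with $e=e_R$. The integer $R=R(g,d)$ will be chosen in Section \ref{descent}. By Lemma \ref{neron}, it suffices to bound the number of $P\in(A\setminus D)(K)$ which are N\'eron integral with respect to $D$ at all $v\notin S$.

The divisor $D$ has at most $\delta$ geometric components, and the stabilizer of $\Theta$ has order at most $d^2$. Hence $q=\#\Sigma\leq\delta d^2$. A Galois automorphism which fixes $\Theta+t$ and $\Theta-t$ fixes $2t$ modulo this stabilizer. So all points of $\Sigma$, and $\Theta$ itself, are rational over an extension of $K$ of degree bounded in terms of $g$, $d$ and $\delta$. A further extension of bounded degree makes $A$ semistable and provides the basis of Lemma \ref{coordinates}. These extensions multiply $s$ by a bounded factor, so we may assume that they are trivial.

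For a point $P$ as above, the divisor
$$2(\Theta-P)+2[-1]^*(\Theta-P)$$
belongs to $|M|$, because $[-1]^*$ acts by inversion on $\operatorname{Pic}^0(A)$. Let $\sigma_P\in H^0(A,M)$ be an equation for it, regarded up to scalars. We record three properties.

\subsubsection{}\label{fibers} \emph{The map $P\mapsto\sigma_P$ is at most $2d^2$ to one.}

Indeed, $\Theta-P$ is one of at most two components of $\dv\sigma_P$, and it determines $P$ up to the stabilizer of $\Theta$.

\subsubsection{}\label{integral} \emph{Every $t\in\Sigma$ lies off $\dv\sigma_P$, and is N\'eron integral with respect to it at all $v\notin S$.}

The components of $\dv\sigma_P-t$ are $(\Theta-t)-P$ and $[-1]^*\bigl((\Theta+t)-P\bigr)$. Both $\Theta-t$ and $\Theta+t$ are contained in $D$, since $\Sigma=-\Sigma$.

\subsubsection{}\label{large} \emph{There is $c_1=c_1(g,d)>0$ such that each component $Y$ of $\dv\sigma_P$ satisfies $\eta(Y)\geq c_1(\fh+h(\sigma_P))$.}

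By symmetry and Lemma \ref{coordinates}(2), $4\eta(Y)=h(\sigma_P)+O(\fh)$. By Lemma \ref{gap}, $\fh=O(\eta(Y))$. Together these give $\fh+h(\sigma_P)=O(\eta(Y))$.

\subsection{Descending through linear subspaces.}\label{descent}
Let $\mathcal E$ be the set of those $\sigma_P$ for which $\fh+h(\sigma_P)\geq C_R$.

\begin{proposition}\label{step}
If $R$ is large enough in terms of $g$ and $d$, the following holds. For every $K$-subspace $W\subset H^0(A,M)$ of dimension $k\geq2$, the elements of $\mathcal E$ in $W$ lie in at most $1+(cq)^s$ proper subspaces of $W$, where $c=c(g,d)$.
\end{proposition}

{\bf Proof.} We may assume that these elements span $W$. By Northcott's theorem we can choose among them a basis $\sigma_1,\dots,\sigma_k$ for which $h_0=\max h(\sigma_i)$ is as small as possible. The elements of height less than $h_0$ then lie in one proper subspace. Scale each $\sigma_i$ so that one of its coordinates in the basis $(s_i)$ equals $1$.

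For $t\in\Sigma$, trivialize the fiber of $M$ at $t$ and consider the linear form
$$\ell_t(y)=\sum_iy_i\,\sigma_i(t)$$
on $K^k$. It is nonzero by \ref{integral}. By Lemma \ref{coordinates}(1), the point $(s_i(t))_i$ has height $\hat h(t)+O(\fh)=O(\fh)$. So all the $\ell_t$ have height at most some $B\geq1$ with $B=O(\fh+h_0)$.

Now let $\sigma=\sum y_i\sigma_i$ be an element of $\mathcal E$ with $h(\sigma)\geq h_0$, and put $H=\fh+h(\sigma)$. By Cramer's rule $h(y)\leq h(\sigma)+\sum h(\sigma_i)+O(1)$. Hence
\begin{equation}\label{heights}
h(y)+B\leq C_2H.
\end{equation}
Here and below, $C_2$ and $C_3$ depend only on $g$ and $d$; in particular they do not depend on $R$ or $q$. We estimate
$$\mu_v=\max_{t\in\Sigma}\lambda_v(\ell_t,y)=\log|y|_v+\log\max_{i,t}\Bigl|\frac{\sigma_i(t)}{\sigma(t)}\Bigr|_v$$
in two ways.

\smallskip
\emph{All places.} Since $k\geq2$, one of the functions $f=\sigma_i/\sigma$ is nonconstant. It has a pole along a component $Y$ of $\dv\sigma$. Theorem \ref{values}, property \ref{large} and the inequality $H\geq C_R$ give
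\begin{equation}\label{all}
\sum_vn_v\mu_v\geq h\bigl((f(t))_{t\in\Sigma}\bigr)\geq\Bigl(\frac{c_1R}{16}-1\Bigr)H.
\end{equation}

\emph{Places outside $S$.} For every place $v$ put
$$b_v=\log|y|_v+\log\max_i\|\sigma_i\|_{v,\sup}-\log\|\sigma\|_{v,\sup}+\kappa_v.$$
By \ref{integral} and Lemma \ref{size}, $\mu_v\leq b_v$ for $v\notin S$. By the triangle inequality, $b_v\geq0$ at finite places and $b_v\geq-\log k$ at archimedean ones. So $\sum_{v\notin S}n_v\mu_v\leq\sum_vn_vb_v+\log k$.

Evaluating $\sigma$ at a torsion point where it does not vanish shows that $\sum n_v\log\|\sigma\|_{v,\sup}\geq0$. By Lemma \ref{coordinates}(1) and our scaling,
$$\sum_vn_v\log\max_i\|\sigma_i\|_{v,\sup}\leq\sum_ih(\sigma_i)+O(\fh).$$
Together with (\ref{heights}) and $\sum n_v\kappa_v=O(\fh)$, this gives
\begin{equation}\label{outside}
\sum_{v\notin S}n_v\mu_v\leq C_3H.
\end{equation}

Let $\Lambda$ be the largest of the constants $\Lambda(k)$ of Lemma \ref{approx} for $2\leq k\leq4^gd$; this range contains $\dim W$. Choose $R$ so that
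$$c_1R/16\geq\Lambda C_2+C_3+1.$$
Subtracting (\ref{outside}) from (\ref{all}) and using (\ref{heights}), we find
$$\sum_{v\in S}n_v\max_{t\in\Sigma}\lambda_v(\ell_t,y)\geq\Lambda\,(h(y)+B).$$
There are $q^s$ ways to choose, for each $v\in S$, a point $t$ attaining the maximum. For each choice, Lemma \ref{approx} confines $y$ to at most $c(k)^s$ proper subspaces.\qed

\subsection{End of the proof.}
Start with $W=H^0(A,M)$ and apply Proposition \ref{step} repeatedly, until all subspaces have dimension at most one. This gives
$$\#\mathcal E\leq\bigl(1+(cq)^s\bigr)^{h^0(M)}.$$
The remaining sections $\sigma_P$ have height less than $C_R$. The number of elements of $K$ of height at most $B$ is at most $c(B)^{[K:\QQ]}$ \cite{LM}, and $[K:\QQ]\leq2s$. So there are at most $c(g,d)^s$ such sections. In view of \ref{fibers} and $q\leq\delta d^2$, the Main Theorem follows.\qed

\subsection{The corollaries.}
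Corollary \ref{cor:simple} follows from the uniform Manin--Mumford theorem \cite[Theorem 1.1]{GGK}: the torsion points on an irreducible subvariety of $A$ are covered by cosets contained in it, whose number is bounded in terms of $g$ and its degree. In a proper subvariety of a simple abelian variety, these cosets are points. So a divisor $Z$ with $Z\cdot\Theta^{g-1}\leq e$ contains fewer than $q_0(g,d)$ torsion points, and $\Sigma$ is $e$-admissible.

For Corollary \ref{cor:level}, assume first that $\Theta$ is geometrically irreducible. Let $Z$ be an effective divisor with $Z\cdot\Theta^{g-1}\leq e$. Intersect $g-1$ general members of $|3\Theta|$ through the origin, to obtain a curve $Q$ with no component in $[n]Z$. Then $[n]^{-1}Q$ contains $A[n]$ and has no component in $Z$. Hence
$$\#(Z\cap A[n])\leq Z\cdot[n]^*Q\leq(3n^2)^{g-1}e.$$
This is less than $n^{2g}$ when $n^2>3^{g-1}e$. For such $n$ the set $A[n]$ is $e$-admissible, and the Main Theorem applies.

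In general, over an extension of bounded degree, $(A,\Theta)$ is a product of principally polarized varieties $(A_i,\Theta_i)$ with $\Theta_i$ geometrically irreducible. By hypothesis $\dim A_i\geq2$. The semiabelian model of $A$ is the product of those of the $A_i$. So a point which is N\'eron integral with respect to $\Theta+A[n]$ projects to points which are N\'eron integral with respect to the $\Theta_i+A_i[n]$. Our proof bounds the N\'eron integral points on each factor, and we multiply these bounds.\qed

\subsection{Towards a single theta divisor.}
The argument has two limits. First, Lemma \ref{gap} fails for $g=1$, where an irreducible divisor is a point and may have height zero. Second, the Subspace Theorem needs the many translates of $\Theta$: they supply the large factor $R$ in (\ref{all}), while leaving (\ref{outside}) unchanged. For $D=\Theta$ there is no such factor. An unconditional bound which is independent of the rank remains open in both cases.

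\begin{thebibliography}{FRSS}

\bibitem[A]{A} D. Abramovich, \emph{Uniformity of stably integral points on elliptic curves}, Invent. Math. 127 (1997), 307--317.

\bibitem[AM]{AM} D. Abramovich and K. Matsuki, \emph{Uniformity of stably integral points on principally polarized abelian varieties of dimension $\leq2$}, arXiv:math/9809023.

\bibitem[Al]{Al} V. Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002), 611--708.

\bibitem[ADT]{ADT} K. Ascher, K. DeVleming and A. Turchet, \emph{Hyperbolicity and uniformity of varieties of log general type}, arXiv:1807.05946.

\bibitem[BIR]{BIR} M. Baker, S. Ih and R. Rumely, \emph{A finiteness property of torsion points}, Algebra Number Theory 2 (2008), 217--248.

\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991), 653--698.

\bibitem[BGS]{BGS} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. 7 (1994), 903--1027.

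\bibitem[CHM]{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem[CZ]{CZ} P. Corvaja and U. Zannier, \emph{On the number of integral points on algebraic curves}, J. Reine Angew. Math. 565 (2003), 27--42.

\bibitem[DP]{DP} S. David and P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa 28 (1999), 489--543.

\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021), 237--298.

\bibitem[E]{E} J.-H. Evertse, \emph{An improvement of the quantitative Subspace theorem}, Compositio Math. 101 (1996), 225--311.

\bibitem[F]{F} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

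\bibitem[FRSS]{FRSS} T. Foster, J. Rabinoff, F. Shokrieh and A. Soto, \emph{Non-Archimedean and tropical theta functions}, Math. Ann. 372 (2018), 891--914.

\bibitem[GGK]{GGK} Z. Gao, T. Ge and L. K\"uhne, \emph{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem[HLY]{HLY} Z. Han, W. Luo and J. Yu, \emph{Uniform Mordell--Lang conjecture for semiabelian varieties}, arXiv:2609.17233.

\bibitem[HS]{HS} M. Hindry and J. Silverman, \emph{The canonical height and integral points on elliptic curves}, Invent. Math. 93 (1988), 419--450.

\bibitem[JLS]{JLS} R. de Jong, N. Looper and F. Shokrieh, \emph{Integral torsion points on abelian varieties over function fields}, arXiv:2601.19757.

\bibitem[JS]{JS} R. de Jong and F. Shokrieh, \emph{Faltings height and N\'eron--Tate height of a theta divisor}, Compositio Math. 158 (2022), 1--32.

\bibitem[KM]{KM} F. Knudsen and D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976), 19--55.

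\bibitem[K]{K} L. K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[LM]{LM} T. Loher and D. Masser, \emph{Uniformly counting points of bounded height}, Acta Arith. 113 (2004), 277--297.

\bibitem[MB]{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).

\bibitem[P]{P} P. Pacelli, \emph{Uniform bounds for stably integral points on elliptic curves}, Proc. Amer. Math. Soc. 127 (1999), 2535--2546.

\bibitem[Si]{Si} J. Silverman, \emph{A quantitative version of Siegel's theorem: integral points on elliptic curves and Catalan curves}, J. Reine Angew. Math. 378 (1987), 60--100.

\bibitem[Y]{Y} X. Yuan, \emph{Arithmetic bigness and a uniform Bogomolov-type result}, arXiv:2108.05625.

\bibitem[Z]{Z} S. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995), 281--300.

\end{thebibliography}
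\end{document}
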